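\documentclass[twoside,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\Ll}{\mathscr{L}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\Pp}{\mathscr{P}}
\newcommand{\R}{\mathscr{R}}
\newcommand{\Ss}{\mathscr{S}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\s}{\mathrm{S}}
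\newcommand{\stwo}{\mathrm{S}^{\langle 2\rangle}}
\newcommand{\Kd}{K({}^{d}\T)}
\newcommand{\Kp}{K^{\oplus}}
\newcommand{\sbar}{\overline{\Sigma}}
\newcommand{\ul}{\underline}
\newcommand{\h}{\mathrm{h}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\colim}{colim}

\begin{document}

\title[D\'evissage for distinguished triangles]{D\'evissage for Neeman's $K$-theory of distinguished triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Neeman associated to every small triangulated category $\T$ a space $\Kd$, built from distinguished triangles and functorial in triangle functors. If $\T$ has a bounded $t$-structure with heart $\A$, there is a comparison map $K(\A)\to\Kd$, which was known to be bijective on $\pi_0$ and $\pi_1$. We prove that it is a homotopy equivalence whenever $\T$ is the homotopy category of a stable $\infty$-category. The proof is a d\'evissage of the simplices of Neeman's construction. It reduces the problem to simplices of dimension at most four, which are governed by Dynkin quivers.
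\end{abstract}

\maketitle

\section{Introduction}

The theorem of the heart identifies the algebraic $K$-theory of a stable homotopy theory carrying a bounded $t$-structure with the $K$-theory of its heart $\A$. In the form proved by Barwick \cite{Bar}, it is a statement about stable $\infty$-categories. The original theorem of Neeman \cite{Ne1,Ne2} had a different aim, namely to recover $K(\A)$ from a triangulated category $\T$. For this purpose Neeman imitated Waldhausen's $\s_\bullet$-construction inside $\T$. The most direct imitation, denoted $\Kd$, uses diagrams in which every square is homotopy cartesian. Its $2$-simplices are the distinguished triangles, its $3$-simplices are octahedra, and it is a functor of $\T$. Neeman's theorem, however, concerns a variant $K({}^{w}\T)$ whose simplices are required to lift to a model of $\T$. This variant is not functorial.

\smallskip

Whether the theorem of the heart holds for $\Kd$ itself was left open in Neeman's survey \cite{Ne3}, where the case of $K_1$ is singled out as a test \cite[Problem 56]{Ne3}. That case was settled by Muro--Tonks--Witte \cite{MTW}, following work of Breuning \cite{Br}. As far as we know, the question has remained open in all degrees $\geq 2$, even for bounded derived categories of abelian categories. The recent refinements of the theorem of the heart \cite{BL,Ef} concern the $K$-theory of the enhancement, and the comparison in \cite{Ra2} with a $K$-theory of the homotopy category is confined to low degrees. The difficulty is that a simplex of $\Kd$ need not come from a coherent diagram, and there is no reason for its truncations to be simplices again.

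\medskip

The purpose of this paper is to answer the question for all triangulated categories that admit an enhancement, whether algebraic or topological.

\begin{theoremA}[Theorem of the heart for $\Kd$, see Theorem \ref{main}]
Let $\C$ be a small stable $\infty$-category with a bounded $t$-structure, let $\A$ be its heart, and let $\T=\h\C$ be its triangulated homotopy category. Then the comparison maps
$$K(\A)\longrightarrow K(\C)\longrightarrow \Kd$$
are homotopy equivalences.
\end{theoremA}

The first equivalence is Barwick's theorem, and the second is new. It follows that the $K$-theory of hearts is functorial in arbitrary triangle functors between such categories, including those which do not lift to the enhancements (Corollary \ref{functorial}). We do not settle the case of a triangulated category without an enhancement (Remark \ref{bare}).

\medskip

\noindent\textbf{Outline of the proof.} Parts of our argument resemble the approach to d\'evissage of Raptis \cite{Ra1}. There, objects are replaced by filtered objects, the $K$-theory of filtered objects is computed by additivity, and a fiber sequence accounts for the passage back. The filtrations may be supplied by a \emph{d\'evissage functor} which is not exact. We likewise apply additivity to filtered simplices of Neeman's construction.

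Whether a simplex is distinguished is decided by a family of \emph{tests}, each of which involves at most four vertices. We declare a sequence of simplices to be exact if it is split by every test. This makes the $n$-simplices, taken modulo the split ones, into an exact $\infty$-category $\E_n$. An additivity theorem for filtered simplices gives
\begin{equation}\label{intro1}
|\Kp(\E_\bullet)|\simeq|K(\E_\bullet)|,
\end{equation}
where $\Kp$ denotes direct sum $K$-theory (Proposition \ref{additivity}). In this exact structure, every simplex of dimension $n\geq5$ has a finite resolution by degenerate simplices. So the right side of \eqref{intro1} is controlled by the $\E_n$ with $n\leq4$ (Proposition \ref{skeletal}).

For $n=2,3,4$, the category $\E_n$ consists of representations of a quiver of type $A_1$, $A_3$, $D_6$, respectively. It is a Frobenius category, so there is a fiber sequence
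\begin{equation}\label{intro2}
\Kp(\Pp_n)\to K(\E_n)\to K(\ul{\E}_n)
\end{equation}
involving its projective objects and its stable category. We compare \eqref{intro2} with the same sequence for coherent simplices. On the left we use truncation as a d\'evissage functor. On the right we construct a bounded $t$-structure and apply the d\'evissage theorem of Burklund--Levy (Theorem \ref{dynkin}).

\medskip

\noindent\textbf{Organization of the paper.} Section 2 recalls Neeman's construction and the $K$-theory of exact $\infty$-categories. Section 3 proves \eqref{intro1} and the reduction to dimension four. Section 4 treats the low dimensions. Section 5 identifies Neeman's simplices with the objects of Sections 3 and 4 and deduces the theorem.

\section{Recollections}

All categories are small and $K$ denotes connective $K$-theory. We write $\iota$ for the maximal subgroupoid and $\map$ for mapping spectra in a stable $\infty$-category. We index $t$-structures homologically, so $\tau_{\leq b}$ is left adjoint to the inclusion of $\C_{\leq b}$. A triangulated category with a bounded $t$-structure is idempotent complete \cite{LC}.

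\subsection{Neeman's $K$-theory}\label{neeman}
For $n\geq0$, consider the poset
$$\Pi_n=\{(i,j)\in\mathbb Z^2: i\leq j\leq i+n+1\}$$
and its automorphism $\varphi(i,j)=(j,i+n+1)$. Its \emph{boundary} consists of the points with $j=i$ or $j=i+n+1$. Following \cite{Ku}, an \emph{$n$-pretriangle} in a triangulated category $\T$ is a functor $X\colon\Pi_n\to\T$ which vanishes on the boundary, together with a natural isomorphism $X\varphi\cong\Sigma X$. A monotone map $\alpha\colon[m]\to[n]$ extends to $\mathbb Z$ by $\alpha(t+m+1)=\alpha(t)+n+1$, so the pretriangles form a simplicial additive category. An inequality $\alpha\leq\beta$ gives a natural transformation $\alpha^*\to\beta^*$.

A $2$-pretriangle is the same as a candidate triangle. For $0\leq a\leq b\leq c\leq n$, we write $X_{abc}$ for the face $X_{ab}\to X_{ac}\to X_{bc}\to\Sigma X_{ab}$ of $X$.

\begin{definition}
An $n$-pretriangle $X$ is \emph{distinguished} if for all integers $i\leq j\leq k\leq l\leq i+n+1$ the triangle
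\begin{equation}\label{MV}
X_{ik}\xrightarrow{\binom{+}{-}}X_{il}\oplus X_{jk}\longrightarrow X_{jl}\longrightarrow X_{k,i+n+1}\cong\Sigma X_{ik}
\end{equation}
is distinguished. We write $\D_n$ for the category of distinguished $n$-pretriangles, and set $\Kd=\Omega|\iota\D_\bullet|$.
\end{definition}

This is the construction of \cite{Ne3}, up to two inessential changes. Neeman records only a finite region of $\Pi_n$, which determines $X$ up to unique isomorphism. He also uses sets of objects in place of groupoids, which gives the same homotopy type by the argument of \cite[Lemma 1.4.1]{Wa}. The objects of $\D_3$ are the special octahedra of \cite{MTW}.

For a stable $\infty$-category $\C$, we model $\s_n\C\simeq\Fun([n-1],\C)$ by the functors $\Pi_n\to\C$ which vanish on the boundary and send the squares occurring in \eqref{MV} to pushouts. Passage to $\T=\h\C$ defines a simplicial functor $\gamma\colon\s_\bullet\C\to\D_\bullet$. It induces the comparison map $K(\C)\to\Kd$.

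\subsection{Exact $\infty$-categories}
We call the exact sequences of an exact $\infty$-category $\E$ \emph{conflations}, and write $\St(\E)$ for its stable envelope \cite{Kl}. For an ordinary exact category, $\St(\E)$ is the bounded derived $\infty$-category. For an additive $\infty$-category $\Ll$ with the split exact structure, we write $\St^\oplus(\Ll)$ and $\Kp(\Ll)$. The stable $\infty$-category $\St^\oplus(\Ll)$ is characterized by two properties: it is generated by the full subcategory $\Ll$, and the mapping spectra between objects of $\Ll$ are connective. We denote these spectra by $\hom_\Ll$. In general $\St(\E)$ is the Verdier quotient of $\St^\oplus(\E)$ by the total complexes of the conflations.

Besides the Additivity and Cofinality Theorems, we use the following results.

\begin{theorem}\label{tools}\
\begin{itemize}
\item[(a)] \cite{SW} The map $K(\E)\to K(\St\E)$ is an equivalence.
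\item[(b)] \cite{Wa,HLS} For a thick subcategory $\Ss'$ of a stable $\infty$-category $\Ss$, the sequence $K(\Ss')\to K(\Ss)\to K(\Ss/\Ss')$ is a cofiber sequence of spectra.
\item[(c)] \cite{Bar} If $\Ss$ has a bounded $t$-structure, then $K(\Ss^\heartsuit)\simeq K(\Ss)$.
\item[(d)] \cite[Theorem 1.3]{BL} Let $F\colon\Ss\to\Ss'$ be an exact functor between idempotent complete stable $\infty$-categories, where $\Ss$ has a bounded $t$-structure. If $F$ is fully faithful on $\Ss^\heartsuit$ and its image generates $\Ss'$ as a thick subcategory, then $K(F)$ is an equivalence.
\end{itemize}
\end{theorem}

In the split case, (a) is the theorem of the heart for weight structures, an instance of the multiple type d\'evissage of \cite{Ra1}.

If $\Ll_\bullet$ is a simplicial additive $\infty$-category with $\Ll_0=0$, then $|\iota\Ll_\bullet|$ is connected, and group completion commutes with realization. Hence
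\begin{equation}\label{gc}
|\iota\Ll_\bullet|\simeq\Omega^\infty|\Kp(\Ll_\bullet)|.
\end{equation}

\subsection{Frobenius categories}
Let $\E$ be an idempotent complete exact $\infty$-category which is \emph{Frobenius}: it has enough projectives and enough injectives, and these form the same subcategory $\Pp$. Its \emph{stable category} $\ul\E$ is the Verdier quotient of $\St(\E)$ by the stable subcategory generated by $\Pp$. We denote the suspension of $\ul\E$ by $\sbar$. The following facts are well known for ordinary categories.

\begin{lemma}\label{frob}\
\begin{itemize}
\item[(a)] The functor $\E\to\ul\E$ identifies $\h\ul\E$ with the quotient of $\h\E$ by the maps that factor through $\Pp$. Every cofiber sequence in $\ul\E$ with end terms $X',X''\in\E$ comes from a conflation $X'\to X\to X''$.
\item[(b)] There is a cofiber sequence $\Kp(\Pp)\to K(\E)\to K(\ul\E)$.
\item[(c)] Let $\Pp\subset\Ll\subset\E$ be a full additive subcategory, and let $\ul\Ll\subset\ul\E$ be the full subcategory spanned by its image. There is a cofiber sequence $\Kp(\Pp)\to\Kp(\Ll)\to\Kp(\ul\Ll)$.
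\end{itemize}
\end{lemma}
\begin{proof}
In $\St^\oplus(\E)$, the objects of $\Pp$ are orthogonal on both sides to the total complexes of conflations. So mapping spectra into or out of them are the same in $\St^\oplus(\E)$ and $\St(\E)$. Thus $\St^\oplus(\Pp)$ is a full subcategory of both. It is thick because $\Pp$ is idempotent complete. This gives (b).

Let $X,Y\in\E$, and let $Y_k\in\St^\oplus(\Pp)$ be the $k$-skeleton of a projective resolution of $Y$. We have $\colim_k\map(P,Y_k)\simeq\map(P,Y)$ for all $P\in\Pp$. Therefore
$$\map_{\ul\E}(X,Y)\simeq\cofib\big(\colim_k\map(X,Y_k)\to\map_{\St\E}(X,Y)\big).$$
The colimit is connective, and its image on $\pi_0$ consists of the maps which factor through $\Pp$. This computes $\pi_0\map_{\ul\E}(X,Y)$. The image of $\E$ is closed under shifts and cofibers, so it is all of $\ul\E$. A map $X''\to\sbar X'$ is realized by pulling back a conflation $X'\to P\to\sbar X'$ with $P\in\Pp$. This proves (a).

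For $X,Y\in\Ll$, the same formula holds in $\St^\oplus(\Ll)/\St^\oplus(\Pp)$, with $\map_{\St\E}(X,Y)$ replaced by its connective cover. The resulting spectrum is $\tau_{\geq0}\map_{\ul\E}(X,Y)$. So this quotient is $\St^\oplus(\ul\Ll)$, and (c) follows from Theorem \ref{tools}(a) and (b).
\end{proof}

\section{The category of filtered simplices}

\noindent\textbf{Assumptions.} In this section $\B$ is an idempotent complete stable $\infty$-category, and $\U\subset\B$ is a full additive subcategory closed under shifts and retracts.

\subsection{Tests}\label{tests}
Let $\Ss$ be a stable $\infty$-category with a jointly conservative family of exact functors $\square\colon\Ss\to\B$, called \emph{tests}. Let $\E\subset\Ss$ be the full subcategory of those $X$ with $\square X\in\U$ for all tests. We make $\E$ an exact $\infty$-category by taking as conflations the cofiber sequences which are split by every test. If the middle term of such a sequence lies in $\E$, then so do the end terms, and conversely.

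\begin{lemma}\label{cube}
Let $(G_S)_{S\subset[k]}$ be a cube of exact endofunctors of $\Ss$ which restrict to exact endofunctors of $\E$. Suppose that for each test $\square$ the cube $(\square G_S)$ is constant in one direction. Put $C_i=\bigoplus_{|S|=k+1-i}G_S$. Then there are exact endofunctors $Z_i$ of $\E$, with $Z_0=C_0$ and $Z_{k+1}=0$, and natural conflations
$$Z_i\to C_i\to Z_{i-1},\qquad 1\leq i\leq k+1.$$
\end{lemma}
\begin{proof}
Let $F_i$ be the total cofiber of the cube obtained by replacing $G_S$ with $0$ for $|S|<k+1-i$. Then $F_i/F_{i-1}\simeq\Sigma^iC_i$. With $Z_i=\Sigma^{-i}F_i$ we get cofiber sequences of the stated form.

Fix a test $\square$. Let $F'_i$ and $C'_i$ be formed in the same way from a face of $(\square G_S)$ transverse to the constant direction. Then $\square F_i\simeq F'_i/F'_{i-1}\simeq\Sigma^iC'_i$. The map $\square F_{i-1}\to\square F_i$ is null, since it factors through $F'_{i-1}/F'_{i-1}$. So $\square$ splits the cofiber sequences, and $\square Z_i\simeq C'_i$ is a direct sum of functors $\square G_S$. Hence $Z_i$ is an exact endofunctor of $\E$. Finally $C'_{k+1}=0$, so $Z_{k+1}=0$.
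\end{proof}

\subsection{The two-dimensional $\s_\bullet$-construction}
Let $\stwo_n(\B)$ be the $\infty$-category of $\B$-valued functors $X$ on the poset of triples $0\leq a\leq b\leq c\leq n$ such that:
\begin{itemize}
\item[(i)] $X_{abc}=0$ if $a=b$ or $b=c$,
\item[(ii)] for $a\leq b\leq c\leq d$, the cube with opposite vertices $X_{abc}$ and $X_{bcd}$ has zero total cofiber.
\end{itemize}
Restriction to the triples $(0,b,c)$ is an equivalence onto the $\infty$-category of diagrams satisfying (i) \cite[Section 2]{DJW}. In particular, $\stwo_2(\B)\simeq\B$, and $\stwo_n(\B)=0$ for $n\leq1$. Precomposition gives simplicial operators $\alpha^*$, and natural transformations $\alpha^*\to\beta^*$ for $\alpha\leq\beta$.

\begin{definition}\label{En}
The tests on $\stwo_n(\B)$ are the functors
$$X\mapsto\cofib(X_{abc}\to X_{abd})\quad\text{and}\quad X\mapsto\cofib(X_{abd}\to X_{acd})$$
for $0\leq a\leq b\leq c\leq d\leq n$. We denote the associated exact $\infty$-category by $\E_n(\B,\U)$.
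\end{definition}

The evaluations $X\mapsto X_{abc}$ occur among the tests. A test of $\alpha^*X$ is a test of $X$, so $\E_\bullet=\E_\bullet(\B,\U)$ is a simplicial exact $\infty$-category.

\subsection{Additivity}
We now compute with the category $\s_q\E_m$ of $m$-simplices equipped with a filtration of length $q$. The argument is Waldhausen's proof of the Additivity Theorem \cite[1.4]{Wa}, run in the direction of $m$.

\begin{proposition}\label{additivity}
Taking subquotients gives an equivalence $|\iota\s_q\E_\bullet|\simeq|\iota\E_\bullet|^q$ for each $q$. Consequently $|\Kp(\E_\bullet)|\to|K(\E_\bullet)|$ is an equivalence.
\end{proposition}
\begin{proof}
Let $p\colon\s_q\E_\bullet\to\E_\bullet$ take the first stage of a filtration, and let $r\colon\s_q\E_\bullet\to\s_{q-1}\E_\bullet$ take the quotient by it. Pushouts make $p$ a cocartesian fibration in each degree, and the simplicial operators preserve cocartesian morphisms.

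For $A\in\E_n$, let $Z(A)$ be the simplicial space whose $m$-simplices consist of a map $\alpha\colon[m]\to[n]$, an object $Y\in\iota\s_q\E_m$ and an equivalence $pY\simeq\alpha^*A$. Since $\E_0=0$, each vertex $v\in[n]$ gives a map $e_v\colon\iota\s_{q-1}\E_\bullet\to Z(A)$, with $\alpha$ constant at $v$. We have $re_v\simeq\id$.

For a monotone map $h\colon[m]\to[1]$, let $\alpha_h$ agree with $\alpha$ on $h^{-1}(0)$ and be constant at $n$ on $h^{-1}(1)$. Then $\alpha\leq\alpha_h$. Pushing $Y$ out along $\alpha^*A\to\alpha_h^*A$ defines a simplicial homotopy from the identity of $Z(A)$ to $e_nr$. So $r$ and all the $e_v$ become equivalences after realization.

It follows that every map $|Z(\beta^*A)|\to|Z(A)|$ is an equivalence. By Quillen's Theorem B, the homotopy fiber of $|\iota p|$ is $|\iota\s_{q-1}\E_\bullet|$. The map $r$ is a retraction onto this fiber, and the first claim follows by induction on $q$.

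The same proof applies to the split exact structure. Realizing in the direction of $q$ now gives the second claim.
\end{proof}

\subsection{D\'evissage by degenerate simplices}
For $n>k$ and $S\subset[k]$, define
\begin{equation}\label{alphaS}
\alpha_S\colon[n]\to[n],\qquad \alpha_S(t)=\begin{cases}t+1&t\in S,\\ t&t\notin S.\end{cases}
\end{equation}
These maps are monotone, and they form a cube as $S$ varies. If $S\neq\varnothing$, then $\alpha_S$ is not injective, so $\alpha_S^*$ factors through a degeneracy.

\begin{proposition}\label{skeletal}
Let $(\B,\U)\to(\B',\U')$ be an exact functor of pairs such that $K(\E_n(\B,\U))\to K(\E_n(\B',\U'))$ is an equivalence for $n\leq4$. Then
$$|\Kp(\E_\bullet(\B,\U))|\to|\Kp(\E_\bullet(\B',\U'))|$$
is an equivalence.
\end{proposition}
\begin{proof}
Let $n\geq5$ and take $k=4$ in \eqref{alphaS}. A test $\square$ involves at most four vertices, so it misses an element of $[4]$, and the cube $(\square\alpha_S^*)$ is constant in that direction. Lemma \ref{cube} and the Additivity Theorem give
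$$\sum_{S\subset[4]}(-1)^{|S|}K(\alpha_S^*)=0\quad\text{on }\pi_*K(\E_n).$$
The term $S=\varnothing$ is the identity. So $\pi_*K(\E_n)$ is generated by degenerate elements, and the normalized chain complex of $\pi_*K(\E_\bullet)$ vanishes in degrees $\geq5$. This holds for both pairs. Our map therefore induces an isomorphism between the spectral sequences of the skeletal filtrations of $|K(\E_\bullet)|$. Now apply Proposition \ref{additivity}.
\end{proof}

\section{D\'evissage for Dynkin quivers}

\noindent\textbf{Assumptions.} In this section $Q$ is a Dynkin quiver, and $\R=\Fun(Q,\mathrm{Sp}^\omega)$ is the $\infty$-category of its representations in finite spectra. We keep the assumptions on $(\B,\U)$.

\subsection{Exceptional objects}
An object $T\in\R$ defines an exact functor
$$\square_T=\map(T,-)\colon\Fun(Q,\B)\to\B.$$
Every operation built from evaluations by finite limits and colimits has this form. The left adjoint of $\square_T$ is $T\otimes-$. Its right adjoint is $T^\sharp\otimes-$, where $\sharp$ is the Serre functor of $\R$, defined by $\map(T',T^\sharp)\simeq\map(T,T')^\vee$. We call $T$ \emph{exceptional} if $\map(T,T)\simeq S^0$, and \emph{normalized} if its values are wedges of copies of $S^0$. Wedges may be empty.

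\begin{lemma}\label{exceptional}
Every exceptional object is a shift of a normalized one, and the latter are determined by their dimension vectors. The normalized exceptional objects can be totally ordered so that $\map(T,T')$ is a wedge of copies of $S^0$ for $T<T'$, and of $S^{-1}$ for $T>T'$. For each of them, the values of $T^\sharp$ are wedges of copies of $S^0$ and $S^1$.
\end{lemma}
\begin{proof}
For every field $k$, the object $k\otimes T\in D^b(kQ)$ is exceptional, hence a shift of an indecomposable representation. Taking $k=\mathbb Q$ and $k=\mathbb F_p$ shows that the integral homology of $T$ is free and concentrated in one degree. So a shift of $T$ is normalized.

The Auslander--Reiten quiver of $kQ$ is directed and independent of $k$ \cite{Ha}. In a total order refining it, $\mathrm{Ext}^1(M,M')=0$ for $M\leq M'$ and $\Hom(M,M')=0$ for $M>M'$. So the homology of the finite spectrum $\map(T,T')$, with any field coefficients, is concentrated in degree $0$ or in degree $-1$, respectively. If $T$ and $T'$ have the same dimension vector, then $\map(T,T')\simeq S^0$. A generator is an equivalence, since it is one with all field coefficients.

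Finally, $T^\sharp(v)=\map(T,P_v)^\vee$, where the normalized exceptional object $P_v$ corepresents evaluation at $v$.
\end{proof}

\begin{definition}
A \emph{test set} is a set $T_1<\dots<T_r$ of normalized exceptional objects which generates $\R$ as a thick subcategory and is preserved by $\sharp$ up to shifts.
\end{definition}

Fix a test set and write $\square_i=\square_{T_i}$. Let $\E(\B,\U)\subset\Fun(Q,\B)$ be the exact $\infty$-category of Subsection \ref{tests}. Using counits and units, define
$$WX=\fib\Big(\bigoplus_iT_i\otimes\square_iX\to X\Big),\qquad HX=\fib\Big(X\to\bigoplus_iT_i^\sharp\otimes\square_iX\Big).$$
The test $\square_k$ splits both maps by means of the summand $i=k$. So for $F=W$ and for $F=H$ we have
\begin{equation}\label{formula}
\square_kFX\simeq\bigoplus_{i\neq k}V_{ki}\otimes\square_iX,
\end{equation}
where $V_{ki}=\map(T_k,T_i)$ and $V_{ki}=\Omega\map(T_i,T_k)^\vee$, respectively. In both cases, $V_{ki}$ is a wedge of copies of $S^0$ for $i>k$, and of $S^{-1}$ for $i<k$.

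For $m\in\U$, the object $T_i\otimes m$ lies in $\E(\B,\U)$. It is projective: the class $T_i\otimes m\to\Sigma Y$ of a conflation is killed by $\square_i$, so it vanishes by adjunction. Dually, $T_i^\sharp\otimes m$ is injective. The test set is preserved by $\sharp$, so $\E(\B,\U)$ is Frobenius. Its projectives are the retracts of sums of objects $T_i\otimes m$. On its stable category,
\begin{equation}\label{WH}
W\simeq\sbar^{-1}\qquad\text{and}\qquad H\simeq\sbar\,\Omega.
\end{equation}
Here $\Omega$ denotes the exact autoequivalence induced by the loop functor of $\Fun(Q,\B)$.

\subsection{A $t$-structure on the stable category}
Suppose that $\B$ has a bounded $t$-structure. Write $\Ss_{\leq b}=\Fun(Q,\B_{\leq b})$, and let $\Ss^b$ consist of those $X$ with $\square_iX\in\B_{\leq b}$ for all $i$.

\begin{lemma}\label{descent}\
\begin{itemize}
\item[(a)] There is a constant $c$ such that $\Ss_{\leq b}\subset\Ss^b\subset\Ss_{\leq b+c}$ for all $b$.
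\item[(b)] The functors $W$ and $H$ preserve $\Ss_{\leq b}$ and $\Ss^b$.
\item[(c)] The iterates $W^r$ and $H^r$ carry $\Ss^b$ into $\Ss^{b-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The object $\square_iX$ is the fiber of a map between finite sums of values of $X$. Conversely, each $P_v$ lies in the thick subcategory generated by the $T_i$.

(b) The functor $T_i\otimes-$ is $t$-exact, and $T_i^\sharp\otimes-$ raises degrees by at most one. With (a), this proves the claim for $\Ss_{\leq b}$. For $\Ss^b$, use \eqref{formula}.

(c) Let $X\in\Ss^b$, and suppose that $\pi_b\square_iX=0$ for $i>j$. In \eqref{formula}, only the summands with $i>k$ contribute to $\pi_b$. Hence $\pi_b\square_kFX=0$ for $k\geq j$. Iterate, starting from $j=r$.
\end{proof}

\begin{proposition}\label{tstructure}
The stable category of $\E=\E(\B,\B)$ has a bounded $t$-structure whose coconnective part $\Y$ is the essential image of $\Ss_{\leq0}$.
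\end{proposition}
\begin{proof}
The subcategory $\Y$ is closed under $\sbar^{-1}$ by Lemma \ref{descent}(b), and under extensions by Lemma \ref{frob}(a). The truncation $\tau_{\leq0}$ preserves projectives, since $T_i\otimes-$ is $t$-exact. It therefore induces a left adjoint to the inclusion $\h\Y\subset\h\ul\E$. These properties characterize the coconnective part of a $t$-structure \cite{KV}.

Let $X\in\E$. By Lemma \ref{descent}, for large $N$ we have $W^NX\in\Ss_{\leq0}$, and $\Hom(X,W^NY)=0$ for all $Y\in\Ss_{\leq0}$. In view of \eqref{WH}, the $t$-structure is bounded.
\end{proof}

\subsection{Truncation as a d\'evissage functor}
Truncation is not exact, but it is additive. This suffices for direct sum $K$-theory.

\begin{lemma}\label{truncation}
Let $\Ss$ be a stable $\infty$-category with a bounded $t$-structure, and let $\Ll\subset\Ss$ be a full additive subcategory closed under all $\tau_{\leq b}$. Let $F\colon\Ll\to\Ll'$ be an essentially surjective additive functor. Suppose that the cofiber of
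$$\hom_\Ll(X,Y)\to\hom_{\Ll'}(FX,FY)$$
is naturally equivalent to a fixed shift of $\tau_{\geq0}\map(X,\Omega Y)$. Then $\Kp(F)$ is an equivalence.
\end{lemma}
\begin{proof}
Let $\Ll_{[a,b]}$ consist of the objects concentrated in degrees $[a,b]$, and let $\Ll'_{[a,b]}$ be the full subcategory spanned by its image. Let $X,Y\in\Ll_{[a,b]}$ and put $X''=\tau_{\leq b-1}X$. Since $\Omega Y\in\Ss_{\leq b-1}$, the vertical cofibers in the square
$$\begin{CD}
\hom(X'',Y)@>>>\hom(X,Y)\\
@VVV @VVV\\
\hom(FX'',FY)@>>>\hom(FX,FY)
\end{CD}$$
agree. So the horizontal cofibers agree too.

If $Y\in\Ll_{[a,b-1]}$, the top map is an equivalence, and hence so is the bottom map. Thus $X\to X''$ and $FX\to FX''$ are reflections into $\St^\oplus(\Ll_{[a,b-1]})$ and $\St^\oplus(\Ll'_{[a,b-1]})$. For general $Y$, the horizontal cofibers are therefore the mapping spectra in the two Verdier quotients, and $F$ induces an equivalence
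$$\St^\oplus(\Ll_{[a,b]})/\St^\oplus(\Ll_{[a,b-1]})\simeq\St^\oplus(\Ll'_{[a,b]})/\St^\oplus(\Ll'_{[a,b-1]}).$$
By Theorem \ref{tools}(a), (b) and induction on $b$, we get $\Kp(\Ll_{[a,b]})\simeq\Kp(\Ll'_{[a,b]})$. Now pass to the union over $a$ and $b$.
\end{proof}

\subsection{The d\'evissage theorem}
For a stable $\infty$-category $\M$, let $\Aut(\M)=\Fun(S^1,\M)$ be the $\infty$-category of pairs $(m,u)$, where $u$ is an automorphism of $m$. Let $\sigma(m)=(m,\id)$. The essential image $\U_\M$ of $\sigma$ consists of the pairs in which $u$ is homotopic to the identity. It is closed under sums, shifts and retracts. The right adjoint of $\sigma$ is $\rho(m,u)=\fib(u-1)$. We have $\rho\sigma\simeq\id\oplus\Omega$, and the unit is the inclusion of the first summand.

\begin{theorem}\label{dynkin}
If $\M$ has a bounded $t$-structure, then $\sigma$ induces an equivalence
$$K(\E(\M,\M))\xrightarrow{\simeq}K(\E(\Aut\M,\U_\M)).$$
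\end{theorem}
\begin{proof}
Denote the two Frobenius categories by $\E$ and $\E'$, and their projectives by $\Pp$ and $\Pp'$. The functors $\sigma$ and $\rho$ commute with the tests and with $T_i\otimes-$. So they are exact, preserve projectives, and induce an adjunction between $\ul\E$ and $\ul\E'$. By Lemma \ref{frob}(b), it suffices to treat the projectives and the stable categories separately.

\emph{Projectives.} A retract of $\sigma P$, for $P\in\Pp$, is a retract of $P$ equipped with an automorphism homotopic to the identity. Hence $\sigma\colon\Pp\to\Pp'$ is essentially surjective. Moreover, $\Pp$ is closed under truncation, and
$$\map(\sigma X,\sigma Y)\simeq\map(X,Y)\oplus\map(X,\Omega Y).$$
Lemma \ref{truncation} gives $\Kp(\Pp)\simeq\Kp(\Pp')$.

\emph{Full faithfulness on the heart.} Equip $\ul\E$ with the $t$-structure of Proposition \ref{tstructure}. By adjunction, the last formula also holds for the mapping spectra of $\ul\E$ and $\ul\E'$. Let $X,Y$ lie in the heart, with $Y$ represented by an object of $\Ss_{\leq0}$. By \eqref{WH} and Lemma \ref{descent}(b),
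$$\Omega Y\simeq\sbar^{-1}HY\in\sbar^{-1}\Y.$$
So $\map_{\ul\E}(X,\Omega Y)$ has no homotopy in degrees $\geq0$. Thus $\sigma$ is fully faithful on the heart.

\emph{Generation.} Let $X=X_0\in\E'$, and define $X_{k+1}=\fib(\sigma\rho X_k\to X_k)$. For $m\in\U_\M$, the counit $\sigma\rho m\to m$ is split surjective with fiber $\Omega m$. By induction, $X_{k+1}\to\sigma\rho X_k\to X_k$ is a conflation in $\E'$, and $\square_iX_k\simeq\Omega^k\square_iX$. The connecting maps compose to a morphism in $\ul\E'$,
$$f_N\colon X\to\sbar^NX_N\simeq H^N(\Sigma^NX_N).$$
Its fiber lies in the stable subcategory generated by the image of $\sigma$.

The object $\Sigma^NX_N$ has the same tests as $X$. Apply Lemma \ref{descent} to the underlying objects of $\Fun(Q,\M)$. For large $N$, it shows that $H^N(\Sigma^NX_N)$ is concentrated in degrees strictly below those of $X$. Then every map from $X$ to it is zero in $\E'$. So $f_N=0$, and $X$ is a retract of the fiber of $f_N$.

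By Theorem \ref{tools}(d), the functor from $\ul\E$ to the idempotent completion of $\ul\E'$ is a $K$-equivalence. By cofinality, so is $\ul\E\to\ul\E'$.
\end{proof}

\subsection{Simplices of dimension at most four}
The next proposition is an abstract form of the classical derived equivalences between the Auslander algebras of types $A_2$ and $A_3$ and path algebras.

\begin{proposition}\label{low}
For $n=2,3,4$ there is an equivalence $\stwo_n(\B)\simeq\Fun(Q,\B)$, natural in $\B$, with $Q$ of type $A_1$, $A_3$, $D_6$, respectively. Up to shifts, it identifies the nonzero tests of Definition \ref{En} with the functors $\square_T$ for $T$ in a test set.
\end{proposition}
\begin{proof}
The case $n=2$ is clear. Write $M_{bc}=X_{0bc}$.

For $n=3$, an object consists of maps $M_{12}\to M_{13}\to M_{23}$ and a null-homotopy of the composite. Equivalently, it is a chain $M_{12}\to F\to M_{13}$, where $F=\fib(M_{13}\to M_{23})$. The six subquotients of this chain are
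$$X_{012},\quad X_{013},\quad X_{023},\quad\Omega X_{123},\quad\cofib(X_{012}\to X_{013}),\quad\Omega\cofib(X_{013}\to X_{023}).$$
So the tests correspond to all six normalized exceptional objects.

For $n=4$, an object consists of a commutative square with vertices $M_{13}$, $M_{14}$, $M_{23}$, $M_{24}$, together with maps $M_{12}\to M_{13}$ and $M_{24}\to M_{34}$ and null-homotopies of $M_{12}\to M_{23}$ and $M_{23}\to M_{34}$. Replace $M_{12}$ by $Z=\cofib(M_{12}\to M_{13})$, and $M_{34}$ by $Y=\fib(M_{24}\to M_{34})$. We obtain, equivalently, a commutative diagram formed by the two paths
$$M_{13}\to Z\to M_{23}\to Y\to M_{24},\qquad M_{13}\to M_{14}\to M_{24}.$$
Put $F=\fib(M_{13}\to M_{14})$. The part of the diagram without $M_{24}$ is equivalent to the chain $F\to M_{13}\to Z\to M_{23}\to Y$, and hence to the chain
$$M_{14}\to Z/F\to M_{23}/F\to Y/F\to\Sigma F.$$
The remaining datum is a map to $M_{24}$ from the pushout $M_{14}\sqcup_{M_{13}}Y\simeq Y/F$. Altogether this is a representation of a quiver of type $D_6$.

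All these constructions use only finite limits and colimits. So the tests have the form $\square_T$, and we may study the objects $T$ in $\R\simeq\stwo_4(\mathrm{Sp}^\omega)$. They generate $\R$, because the evaluations $M_{bc}$ are tests.

The tests in dimension $4$ are the composites of a face $d_i$ with a test in dimension $3$. There are adjunctions $d_i\dashv s_i\dashv d_{i+1}$, and the degeneracies are fully faithful. So each $d_i$ has one fully faithful adjoint, and therefore both of its adjoints $d_{i!}$ and $d_{i*}$ are fully faithful. By the case $n=3$, the objects $T$ are, up to shifts, the exceptional objects lying in the image of some $d_{i!}$. Likewise, the objects $T^\sharp$ are the exceptional objects lying in the image of some $d_{i*}$.

For $i\leq3$ we have $d_{i*}=s_i=(d_{i+1})_!$. It remains to show that $d_{4*}$ and $d_{0!}$ have the same image. The kernel of $d_4$ consists of those $X$ with $M_{bc}=0$ for $c<4$. It is generated by the objects corepresenting $X\mapsto X_{0b4}$. So the image of $d_{4*}$, which is the right orthogonal of this kernel, is
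$$\{X: X_{0b4}=0\text{ for all }b\}.$$
Reversing the order of $[4]$ and taking Spanier--Whitehead duals preserves this subcategory and exchanges $d_{4*}$ with $d_{0!}$. This proves the claim.
\end{proof}

Propositions \ref{skeletal} and \ref{low} and Theorem \ref{dynkin} combine to give the following.

\begin{corollary}\label{combined}
If $\M$ has a bounded $t$-structure, then $\sigma$ induces an equivalence
$$|\Kp(\stwo_\bullet\M)|\xrightarrow{\simeq}|\Kp(\E_\bullet(\Aut\M,\U_\M))|.$$
\end{corollary}

\section{Distinguished simplices}

\noindent\textbf{Assumptions.} In this section $\C$ is a stable $\infty$-category with a bounded $t$-structure, $\A$ is its heart, and $\T=\h\C$.

\subsection{Split simplices}
Let $\V_n$ be the category of $n$-pretriangles $X$ in $\T$ such that $\Hom(t,-)$ sends each face $X_{abc}$ to a long exact sequence, for all $t\in\T$. It contains $\D_n$. We make it an exact category using the termwise split exact sequences.

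For an interior point $p=(i,j)$ of $\Pi_n$, consider the rectangle
$$R_p=\{(a,b): i\leq a<j\leq b<i+n+1\}.$$
For $x\in\T$, let $L_px$ be the pretriangle which is constant at $\Sigma^kx$ on $\varphi^kR_p$ and zero elsewhere. The functor $L_p$ is left adjoint to evaluation at $p$, and right adjoint to evaluation at the last point of $R_p$. There are finitely many interior points modulo $\varphi$. Hence $\V_n$ is Frobenius, and its subcategory $\Pp_n(\T)$ of projectives consists of the retracts of finite sums of objects $L_px$. The simplicial operators preserve projectives, since $\alpha^*L_px$ is zero or of the same form.

Similarly, we equip $\s_n\C$ with the termwise split cofiber sequences. This is the Frobenius category $\E(\C,\C)$ of Section 4, for the linear quiver $A_n$ and the test set of all normalized exceptional objects. Denote its projectives by $\Pp_n(\C)$. They are generated by the images of the left adjoints of the evaluations, and $\gamma$ sends these adjoints to the $L_p$. By adjunction, $\gamma$ induces an equivalence $\h\Pp_n(\C)\simeq\Pp_n(\T)$. In particular, $\Pp_n(\T)\subset\D_n$.

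\begin{lemma}\label{split}
The map $\Kp(\Pp_n(\C))\to\Kp(\Pp_n(\T))$ is an equivalence.
\end{lemma}
\begin{proof}
The subcategory $\Pp_n(\C)\subset\Fun([n-1],\C)$ is closed under truncation. The cofiber of $\tau_{\geq0}\map(X,Y)\to\pi_0\map(X,Y)$ is $\Sigma^2\tau_{\geq0}\map(X,\Omega Y)$. So Lemma \ref{truncation} applies.
\end{proof}

\subsection{Triangles}
Let $\M$ be the stable category of $\s_2\C$. By Proposition \ref{tstructure}, it has a bounded $t$-structure. The next proposition is a coherent version of Heller's description of triangulations \cite{He}.

\begin{proposition}\label{heller}
There is a fully faithful exact functor $\ul\V_2\to\Aut(\M)$ which identifies $\gamma\colon\M\to\ul\V_2$ with $\sigma$. An object of $\V_2$ is a distinguished triangle if and only if its image lies in $\U_\M$.
\end{proposition}
\begin{proof}
Let $\N$ be the Frobenius category of unbounded complexes in $\T$ on which every $\Hom(t,-)$ is exact. Shifting by three places and applying $\Sigma^{-1}$ defines an autoequivalence $\Phi$ of $\N$. An object of $\V_2$ is a complex $N\in\N$ with an isomorphism $\Phi N\cong N$.

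The mapping spectra of $\ul\N$ and $\ul\V_2$ are computed by the usual $\Hom$-complexes. For two objects of $\V_2$, the $\Hom$-complex in $\V_2$ is the kernel of $1-\Phi$ on the $\Hom$-complex in $\N$. The map $1-\Phi$ is surjective, because each term of this complex is a product whose factors are permuted freely by $\Phi$. So the kernel is the fiber, and $\ul\V_2$ embeds fully faithfully in the equalizer of $\Phi$ and $\id$ on $\ul\N$.

We claim that the composite $e\colon\M\to\ul\V_2\to\ul\N$ is an equivalence. By Freyd \cite{Fr}, the finitely presented functors on $\T$ form a Frobenius abelian category whose projectives are the representable functors. The objects of $\N$ are the complete resolutions in this category, so $\h\ul\N$ is its stable category. In these terms, $e$ sends $X\in\s_2\C$ to the cokernel of $\Hom(-,X_{01})\to\Hom(-,X_{02})$.

Arrows and commutative squares in $\T$ lift to $\C$, so $\h e$ is essentially surjective and full. If the cokernel is projective, then $X_{01}\to X_{02}$ is isomorphic to the sum of an identity and a zero map, and so $X\in\Pp_2(\C)$. Thus $\h e$ is a full triangle functor with zero kernel. Such a functor is faithful, and the claim follows.

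The lift of $e$ to the equalizer is an equivalence $\Phi e\simeq e$. This trivializes $\Phi$, identifies the equalizer with $\Aut(\M)$, and identifies $\gamma$ with $\sigma$.

Every distinguished triangle is isomorphic to one in the image of $\gamma$. Conversely, if $X\simeq\gamma Y$ in $\ul\V_2$, then $X$ is a retract of $\gamma Y\oplus P$ for some $P\in\Pp_2(\T)$. Retracts of distinguished triangles are distinguished, so $X$ is distinguished.
\end{proof}

\subsection{Higher simplices}
Stable categories of pretriangles were studied by K\"unzer \cite{Ku}. We need the following description of them.

\begin{proposition}\label{higher}
Taking two-dimensional faces defines equivalences of simplicial $\infty$-categories
$$\ul{\s_\bullet\C}\simeq\stwo_\bullet(\M),\qquad\ul\V_\bullet\simeq\stwo_\bullet(\ul\V_2),$$
compatible with $\gamma$. The second restricts to an equivalence $\ul\D_\bullet\simeq\E_\bullet(\Aut\M,\U_\M)$.
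\end{proposition}
\begin{proof}
Let $X\in\V_n$. Its degenerate two-dimensional faces are projective. Consider the cube of faces with opposite vertices $X_{abc}$ and $X_{bcd}$. A point of $\Pi_2$ involves at most two of the three vertices of a triangle, so at each point the cube is constant in one direction. Its total complex is therefore termwise contractible, and vanishes in $\St(\V_2)$. Thus the faces of $X$ form an object of $\stwo_n(\ul\V_2)$. The same follows for $\s_n\C$, because $\M\to\ul\V_2$ is conservative. These constructions are exact and annihilate projectives, so they descend to simplicial functors on the stable categories. They are equivalences for $n\leq2$.

Let $\lambda\colon[n]\to[2]$ be a monotone surjection, and let $\alpha=(0,b,c)$ be its least section. Then $\lambda\alpha=\id$ and $\alpha\lambda\leq\id$. So $\lambda^*$ is left adjoint to $\alpha^*$, in both the source and the target. Consequently our functors are fully faithful on maps out of the objects $\lambda^*m$. It suffices to show that these objects generate both sides.

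In the target this is clear, since the $\lambda^*$ are the left adjoints of the evaluations at the triples $(0,b,c)$. In the source, let $n\geq3$ and use the cube \eqref{alphaS} with $k=2$. At each point of $\Pi_n$, the cube $(\alpha_S^*X)$ is constant in one direction. So $X$ has a finite termwise split coresolution by sums of the $\alpha_S^*X$ with $S\neq\varnothing$. For $\s_n\C$ this is Lemma \ref{cube}, and for $\V_n$ it is the total complex. These objects are degenerate, and we conclude by induction on $n$.

It remains to identify $\ul\D_n$. The automorphism $\varphi$ replaces \eqref{MV} by its suspension with one sign changed, so it preserves the condition of being distinguished. It is therefore enough to consider \eqref{MV} for
$$(i,j,k,l)=(a,b,c,d)\quad\text{and}\quad(i,j,k,l)=(b,c,d,a+n+1),$$
where $0\leq a\leq b\leq c\leq d\leq n$.

Cofibers in $\ul\V_2$ are mapping cones. In the cone of $X_{abc}\to X_{abd}$ we may cancel the identity of $X_{ab}$, and in the cone of $X_{abd}\to X_{acd}$ the identity of $X_{ad}$. This removes a projective summand from each and leaves
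$$X_{ac}\to X_{ad}\oplus X_{bc}\to X_{bd}\to\Sigma X_{ac},\qquad X_{ac}\to X_{bd}\to X_{cd}\oplus\Sigma X_{ab}\to\Sigma X_{ac}.$$
The first is \eqref{MV} for the first quadruple. The rotation of the second is \eqref{MV} for the second quadruple, with two signs changed. By Proposition \ref{heller}, $X$ is distinguished exactly when all its tests lie in $\U_\M$. Finally, an object of $\stwo_n(\Aut\M)$ with this property takes values in $\U_\M\subset\ul\V_2$, so it comes from $\ul\V_n$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}[Theorem of the Heart]\label{main}
The maps $K(\A)\to K(\C)\to\Kd$ are homotopy equivalences.
\end{theorem}
\begin{proof}
The first map is an equivalence by Theorem \ref{tools}(c). By Lemma \ref{frob}(c) and Propositions \ref{heller} and \ref{higher}, the functor $\gamma$ induces a map of cofiber sequences of spectra
$$\begin{CD}
|\Kp(\Pp_\bullet(\C))|@>>>|\Kp(\s_\bullet\C)|@>>>|\Kp(\stwo_\bullet\M)|\\
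@VVV @VV{\gamma}V @VV{\sigma}V\\
|\Kp(\Pp_\bullet(\T))|@>>>|\Kp(\D_\bullet)|@>>>|\Kp(\E_\bullet(\Aut\M,\U_\M))|.
\end{CD}$$
The left vertical map is an equivalence by Lemma \ref{split}. The right one is an equivalence by Corollary \ref{combined}, since $\M$ has a bounded $t$-structure. So the middle one is an equivalence. By \eqref{gc}, its underlying map of spaces is $|\iota\s_\bullet\C|\to|\iota\D_\bullet|$. Taking loop spaces gives the result.
\end{proof}

\begin{corollary}\label{functorial}
Let $\C$ and $\C'$ be stable $\infty$-categories with bounded $t$-structures, with hearts $\A$ and $\A'$. Every triangle functor $F\colon\h\C\to\h\C'$ induces a map of spectra $K(\A)\to K(\A')$, compatibly with composition. If $F$ comes from an exact functor $\C\to\C'$, this map agrees with the usual one.
\end{corollary}
\begin{proof}
The spectrum $\Omega|\Kp(\D_\bullet)|$ is functorial in triangle functors, and the comparison map is natural in exact functors.
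\end{proof}

\begin{example}(Derived categories)
For every small abelian category $\A$ we obtain $K(\A)\simeq K({}^dD^b(\A))$. In particular, if $X$ is a smooth projective variety, then $K(X)\simeq K({}^dD^b(\mathrm{Coh}\,X))$. So all triangle functors between such derived categories act on $K$-theory, including the functors of \cite{RV}, which are not of Fourier--Mukai type.
\end{example}

\begin{remark}\label{bare}
The proof uses the enhancement to trivialize $\Phi$ coherently in Proposition \ref{heller}. For a bare triangulated category, Heller's theorem provides such a trivialization only on the homotopy category of $\ul\N$, and our argument does not apply. The case of $K_1$ is known in that generality \cite{MTW}.
\end{remark}

\end{document}
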